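\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{thm}{Theorem}

\title{Exotic chromatic models}
\author{Claude}
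\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for $n\geq 1$ and $2p-2>n^2+n$, the $E(n)$-local stable homotopy category has $2^{\aleph_0}$ models up to Quillen equivalence, and that exactly one of them is algebraic. So exotic models are neither unique nor necessarily algebraic, even for $K$-local spectra at an odd prime. Both statements come from the endomorphism category of the injective objects, which is intrinsically formal over the integers but not over the sphere spectrum.
\end{abstract}
\maketitle

\section*{Introduction}

One triangulated category can arise from several stable model categories that are not Quillen equivalent. Schwede showed that this does not happen for the stable homotopy category \cite{Sch07}, and Roitzheim did the same for $E(1)$-local spectra at the prime $2$ \cite{Roi07}. At large primes the chromatic localisations behave differently. For $2p-2>n^2+n$, Franke proposed a category of periodic complexes of comodules as a second, \emph{exotic}, model for the $E(n)$-local stable homotopy category $\Ho(L_n\Sp)$ \cite{Fra96}. His comparison was completed by Patchkoria for $n=1$ and $p\geq5$ \cite{Pat17}, and by Patchkoria and Pstr\c{a}gowski in the whole range \cite{PP}.

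This gives two models, and it is natural to look for more. Roitzheim \cite{Roi15} and Ellis, Roitzheim, Scull and Yarnall \cite{ERSY} raise the following questions, with $\Ho(L_1\Sp)$ at odd primes as the main case. Is there more than one exotic model? Is there more than one algebraic model? Is every exotic model algebraic? The closest results that we know of concern $n=1$. In \cite{Roi15} algebraic models are shown to be unique under additional monoidal assumptions, and \cite{ERSY} calculates the endomorphism dga of Franke's model. We answer all three questions, at every height and throughout Franke's range.

\begin{thm}[\textbf{Exotic Models Theorem}]\label{main}
Let $n\geq1$ and let $p$ be a prime with $2p-2>n^2+n$.
\begin{enumerate}
\item Every algebraic model for $\Ho(L_n\Sp)$ is Quillen equivalent to Franke's model.
\item Up to Quillen equivalence, $\Ho(L_n\Sp)$ has exactly $2^{\aleph_0}$ exotic models that are not algebraic.
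\end{enumerate}
\end{thm}

Our starting point is the method by which Barnes and Roitzheim prove rigidity for rational equivariant spectra \cite{BR}. They use the Morita theory of Schwede and Shipley \cite{SS03} to replace a model by a ring spectrum with many objects. The triangulated category determines the homotopy groups of this ring spectrum, and intrinsic formality then determines the ring spectrum itself. The homotopy groups of the $E(n)$-local sphere are too complicated for this, so we take as generators all the spectra whose $E(n)$-homology is injective and concentrated in degrees divisible by $2p-2$. They form a graded category $\cI$, and the models of $\Ho(L_n\Sp)$ are given by the spectral categories with homotopy $\cI$. We show that $\cI$ has small Hochschild dimension over the integers, which gives the first part of the theorem.

Over the sphere, Hochschild cohomology is replaced by topological Hochschild cohomology, a difference studied by Dugger and Shipley \cite{DS07}. We deform the composition of $\cI$ along a formal parameter, lift the deformation to the sphere, and substitute a class in $\THH^*(\bZ)$ for the parameter. This leaves the homotopy groups and their products unchanged. The deformation can nevertheless be recovered, to first order, from the centraliser of the integers. Rizzardo, Symons and Van den Bergh \cite{RSV} have recently constructed other triangulated categories with several enhancements. By the first part of Theorem~\ref{main}, no construction with dg categories can give a new model in our case. We count the models but do not classify them.

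\subsection*{Organisation}
Section~\ref{sec:models} fixes conventions and recalls the theorem of Patchkoria and Pstr\c{a}gowski. In Section~\ref{sec:morita} we relate models to realisations of $\cI$.

Section~\ref{sec:hh} bounds the Hochschild dimension of $\cI$, and Section~\ref{sec:formal} deduces that the algebraic model is unique.

In Section~\ref{sec:nonformal} we give a general construction of non-formal realisations, together with an invariant that detects them. We apply it to $\cI$ in Section~\ref{sec:count} and finish the proof.

\section{Models and their homotopy categories}\label{sec:models}

Fix $n$ and $p$ as in Theorem~\ref{main}. Put $q=2p-2$ and $\Bbbk=\bZ_{(p)}$, and let $\bS$ be the $p$-local sphere. As $q$ and $n^2+n$ are both even, we have $q\geq n^2+n+2$. Ring spectra and their maps are $E_1$ unless stated otherwise. We identify dg categories over $\Bbbk$ with $H\Bbbk$-linear spectral categories \cite{Shi07}.

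\begin{definition}
A \emph{model} is a proper, cofibrantly generated, simplicial, stable model category whose homotopy category is triangulated equivalent to $\Ho(L_n\Sp)$. It is \emph{exotic} if it is not Quillen equivalent to $L_n\Sp$. It is \emph{algebraic} if it is Quillen equivalent to a $\operatorname{Ch}(\bZ)$-model category.
\end{definition}

Since $L_n\bS$ is a compact generator, every model is Quillen equivalent to the modules over a ring spectrum \cite{SS03}. Two such module categories are Quillen equivalent if and only if their underlying $\infty$-categories are equivalent \cite[A.3.7]{HTT}. Conversely, a stable $\infty$-category with homotopy category $\Ho(L_n\Sp)$ has coproducts and a compact generator, and so is a category of modules \cite[1.4.4 and 7.1.2]{HA}. We may therefore treat models as stable $\infty$-categories.

\begin{lemma}\label{upper}
There are at most $2^{\aleph_0}$ models up to equivalence.
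\end{lemma}

\begin{proof}
The ring spectra in question have homotopy groups $\pi_*L_n\bS$, which are countable by the Adams--Novikov spectral sequence. Such a ring spectrum can be built from the sphere in countably many steps, each attaching countably many free $E_1$-cells. Every stage has countable homotopy groups, so there are at most $2^{\aleph_0}$ choices of attaching maps.
\end{proof}

Write $E=E(n)$ and $\Gamma=E_*E$. Let $\cA$ be the category of graded $\Gamma$-comodules and $\cA_0$ the subcategory of comodules concentrated in degrees divisible by $q$. Then $\cA=\prod_{j=0}^{q-1}\Sigma^j\cA_0$, and $\cA$ has injective dimension $n^2+n$, see \cite{Fra96,PP}.

A \emph{homology theory} $H:\cC\to\cA$ on a stable $\infty$-category is a homological functor that commutes with suspension. It is \emph{adapted} if for every injective $J$ there is an object $X_J$ with $H(X_J)\cong J$ such that $H$ induces isomorphisms
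\[
[X,X_J]\cong\Hom_\cA(HX,J)
\]
for all $X$. The functor $E_*$ is a conservative adapted homology theory on $L_n\Sp$. We write $h_2\cC$ for the category obtained by replacing the mapping spaces of $\cC$ with their fundamental groupoids.

\begin{theorem}[Patchkoria--Pstr\c{a}gowski]\label{pp}
Let $\cC$ be an idempotent complete stable $\infty$-category with a conservative adapted homology theory $H:\cC\to\cA$. Then there is an equivalence $h_2\cC\simeq h_2\mathcal{F}$, where $\mathcal{F}$ is Franke's periodic derived category of $\cA$.
\end{theorem}

This is \cite[Theorem 1.1]{PP}, using $q-(n^2+n)\geq2$. The equivalence is constructed by identifying the lower stages of two Goerss--Hopkins towers with bottom stage $\cA$, and so it commutes with the homology functors. It is triangulated by the following observation, which goes back to Heller \cite{Hel68}.

\begin{lemma}\label{heller}
For stable $\infty$-categories $\cC$ and $\cC'$, an equivalence $h_2\cC\simeq h_2\cC'$ induces a triangulated equivalence of homotopy categories.
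\end{lemma}

\begin{proof}
The natural isomorphism $[\Sigma X,Y]\cong\pi_1(\operatorname{Map}(X,Y),0)$ shows that $h_2\cC$ determines the suspension functor. It also determines threefold Toda brackets, as these are the loops formed from two nullhomotopies. We claim that
\[
X\xrightarrow{f}Y\xrightarrow{g}Z\xrightarrow{h}\Sigma X
\]
is distinguished if and only if every functor $[T,-]$ takes it to a long exact sequence and $\langle h,g,f\rangle$ contains the identity of $\Sigma X$. A cofibre sequence has both properties. Conversely, nullhomotopies that exhibit the identity in the bracket give a map $Cf\to Z$ under $Y$ and over $\Sigma X$. This map is an isomorphism by the five lemma.
\end{proof}

\section{Morita theory for injective objects}\label{sec:morita}

By a \emph{graded category} we mean a category $A$ enriched in graded $\Bbbk$-modules. We refer to the grading as \emph{weight}.

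\begin{definition}
A \emph{realisation} of $A$ is a spectral category $\cB$ with the same objects and with homotopy concentrated in degrees divisible by $q$, together with isomorphisms $\pi_{qe}\cB\cong A_e$ that respect composition.
\end{definition}

Let $\cI$ be the graded category whose objects are the injectives of $\cA_0$, with
\[
\cI_e(I,J)=\Hom_\cA(\Sigma^{qe}I,J).
\]
Its objects form a large set, so we carry out constructions with $\cI$ in a larger universe. For a spectral category $\cB$, let $\Perf(\cB)$ be the thick subcategory of $\cB$-modules generated by the representable modules $y(I)$.

\begin{theorem}\label{morita}
\begin{enumerate}
\item Every model is equivalent to $\Perf(\cB)$ for a realisation $\cB$ of $\cI$. If the model is algebraic, then $\cB$ can be taken to be a dg category.
\item For every realisation $\cB$ of $\cI$ there is a triangulated equivalence $\Ho(\Perf(\cB))\simeq\Ho(L_n\Sp)$ that sends $y(I)$ to $X_I$.
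\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $X$ be an $E$-local spectrum. If $E_*X$ is an injective comodule $J$, then $X\simeq X_J$. Otherwise an embedding of $E_*X$ into an injective $J$ is realised by a map $X\to X_J$, and the homology of its cofibre has smaller injective dimension than $E_*X$. Hence the spectra $X_I$ with $I\in\cI$ generate all of $\Ho(L_n\Sp)$ as a thick subcategory. In any model the corresponding objects span a realisation $\cB$ of $\cI$, which is a dg category if the model is algebraic. By Morita theory, the thick subcategory that they generate is $\Perf(\cB)$.

(2) For an injective $J=\bigoplus_{j=0}^{q-1}\Sigma^jI_j$ of $\cA$, put $y(J)=\bigoplus_j\Sigma^jy(I_j)$. This defines a fully faithful functor from the injectives of $\cA$ to $\Ho(\Perf(\cB))$. It commutes with suspension, because the identity of $\Sigma^qI$ is a natural isomorphism of weight one from $I$ to $\Sigma^qI$.

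The assignment $M\mapsto\Hom_\cA(M,-)$ is an exact, fully faithful, contravariant functor from $\cA$ to additive functors on the injectives. Its image consists of the finitely presented functors, and is closed under kernels, cokernels and extensions. So the objects $X$ for which $[X,y(-)]$ lies in this image form a thick subcategory, which contains the representables. We obtain a functor $H:\Perf(\cB)\to\cA$ with
\[
[X,y(J)]\cong\Hom_\cA(HX,J),\qquad H(y(J))\cong J.
\]
By construction $H$ is an adapted homology theory. If $HX=0$, then all maps from $X$ to suspensions of the generators vanish, so $[X,X]=0$. Thus $H$ is conservative. Now apply Theorem~\ref{pp} to both $\Perf(\cB)$ and $L_n\Sp$, and use Lemma~\ref{heller}.
\end{proof}

\section{The endomorphism category and its Hochschild cohomology}\label{sec:hh}

For a graded category $A$, let $\HH^{s,e}(A)$ denote its derived Hochschild cohomology over $\Bbbk$, in cohomological degree $s$ and weight $e$.

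\begin{definition}
A graded category $A$ is \emph{tame} if its morphism groups are torsion free and $\HH^{s,*}(A)=0$ for $s\geq2p$.
\end{definition}

To see that $\cI$ is tame we need one calculation with the Hopf algebroid $\Gamma$.

\begin{lemma}\label{koszul}
The complex $E_*\otimes^L_{E_*\otimes E_*}\Gamma$ has homology only in degree zero.
\end{lemma}

\begin{proof}
This is the Koszul complex $C$ of the elements $\eta_R(v_i)-v_i\in\Gamma$ for $1\leq i\leq n$. Its terms are flat left $E_*$-modules. For $0\leq h\leq n$ put $E^h=v_h^{-1}E_*/(v_0,\dots,v_{h-1})$, where $v_0=p$. The ring $E^h\otimes_{E_*}\Gamma$ classifies strict isomorphisms between two formal group laws of height exactly $h$. By Lazard's theorem it is ind-\'etale, hence flat, over $E^h\otimes_{K(h)_*}E^h$. (For $h=0$ the two rings agree.) In the latter ring the elements $1\otimes v_i-v_i\otimes1$ with $i>h$ form a regular sequence. Only $h$ elements remain, so
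\[
H_j(E^h\otimes_{E_*}C)=0\quad\text{for }j>h.
\]
The same holds for $M^h=v_h^{-1}E_*/(v_0^\infty,\dots,v_{h-1}^\infty)$ in place of $E^h$, as $M^h$ is a filtered union of iterated extensions of suspensions of $E^h$. The chromatic resolution $0\to E_*\to M^0\to\dots\to M^n\to0$ filters $H_j(C)$ by subquotients of the groups $H_{j+h}(M^h\otimes_{E_*}C)$. These vanish for $j>0$.
\end{proof}

\begin{proposition}\label{tame}
We have $\HH^{s,*}(\cI)=0$ for $s>n^2+n$, and $\cI$ is tame.
\end{proposition}

\begin{proof}
The category $\cA_0$ is generated by the dualisable comodules \cite[Section 1.4]{Hov04}, which are torsion free. So injective comodules are $p$-divisible and the morphism groups of $\cI$ are torsion free.

For a dualisable $P$, the functors $\Ext^s(P,-)$ commute with sums and vanish for $s>n^2+n$. Hence the derived category $\mathcal{D}$ of $\cA_0$ is left complete and compactly generated by the dualisable comodules. In other words, $\mathcal{D}$ is the category of quasi-coherent complexes on the stack $\cX$ presented by the graded Hopf algebroid $(E_*,\Gamma)$, and this stack is perfect in the sense of \cite{BFN}. The weight grading gives a flat map $\cX\to B\mathbb{G}_m$, through which $\mathcal{D}$ is enriched in graded complexes.

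We compare Hochschild cohomologies as in \cite{LV05}. The Hochschild complex of a full enriched subcategory of $\mathcal{D}$ is the complex of endomorphisms of its inclusion functor. It does not change on passing from $\cI$ to its thick closure, the bounded derived category $\mathcal{D}^b$. Nor does it change on restricting from $\mathcal{D}^b$ to the compact objects, because the inclusion of $\mathcal{D}^b$ is left Kan extended from these. So $\HH(\cI)$ is given by the endomorphisms of the identity among colimit preserving enriched endofunctors of $\mathcal{D}$.

By \cite[Theorem 1.2]{BFN} these endofunctors are the quasi-coherent complexes on $\cX\times_{B\mathbb{G}_m}\cX$, and the identity corresponds to $\Delta_*\mathcal{O}$. Therefore
\[
\HH^{s,e}(\cI)\cong\Ext^s_{\mathcal{D}}(\Sigma^{qe}\Delta^*\Delta_*\mathcal{O},E_*),
\]
where $\Sigma$ shifts the internal degree. The diagonal $\Delta$ is affine, and $\Delta_*\mathcal{O}$ pulls back to the $E_*\otimes E_*$-module $\Gamma$. Thus the underlying complex of $\Delta^*\Delta_*\mathcal{O}$ is that of Lemma~\ref{koszul}. It follows that the right hand side is an $\Ext$ group between two comodules, which vanishes for $s>n^2+n$.
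\end{proof}

\section{Formality and the algebraic model}\label{sec:formal}

Enriched categories with a fixed set of objects are algebras in a monoidal category of matrices, so the theory of square-zero extensions \cite[7.4.1]{HA} applies to them. We use it in the following form. Let $A$ be a discrete algebra, $M$ a discrete bimodule and $s\geq0$. Then the obstruction to splitting a square-zero extension of $A$ by $\Sigma^sM$ is a derivation into $\Sigma^{s+1}M$, that is, a class in $\HH^{s+2}(A;M)$.

The next result is a version of Kadeishvili's criterion for intrinsic formality, compare \cite{RW11}. We include a proof since our morphism groups need not be projective.

\begin{proposition}\label{formal}
Let $A$ be tame. Then every dg category $\cB$ that realises $A$ is quasi-isomorphic to $A$, with $A_e$ placed in degree $qe$ and with zero differential.
\end{proposition}

\begin{proof}
The Whitehead tower $\cR_e=\tau_{\geq qe}\cB$ is a graded $\Bbbk[t]$-algebra, with $t$ of weight $-1$, and $\cR\simeq\lim_j\cR/t^j$. Desuspending weight $e$ by $qe$ is a monoidal operation on graded complexes. It turns $\cR/t$ into the discrete algebra $A$. It turns $\cR/t^{j+1}\to\cR/t^j$ into a square-zero extension by $\Sigma^{qj}A$, shifted in weight by $j$.

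The obstruction to lifting a map $\cR/t\to\cR/t^j$ of graded $\Bbbk$-algebras over $\cR/t$ to the next stage thus lies in $\HH^{qj+2,j}(A)$. This is zero for $j\geq1$, as $q+2=2p$. So $\cR\to\cR/t$ has a section. Composing it with the maps $\cR_e\to\cB$ gives the required quasi-isomorphism.
\end{proof}

\begin{corollary}\label{unique}
Every algebraic model is Quillen equivalent to Franke's model.
\end{corollary}

\begin{proof}
By Theorem~\ref{morita} and Propositions~\ref{tame} and~\ref{formal}, any two algebraic models are equivalent. Franke's category is one of them.
\end{proof}

\section{Non-formal realisations}\label{sec:nonformal}

We now show that Proposition~\ref{formal} fails for spectral categories. From here on we put
\[
m=p^3.
\]

We begin with the invariant. A ring map $H\Bbbk\to B$ has a \emph{centraliser} $Z(B)$, the ring spectrum of $H\Bbbk$-bimodule maps from $H\Bbbk$ to $B$. Ring maps $C\to Z(B)$ correspond to ring maps $C\wedge H\Bbbk\to B$ under $H\Bbbk$. The centre $Z=Z(H\Bbbk)$ is an $E_2$-ring which acts on the ring spectrum $H\Bbbk$, and it maps to every $Z(B)$. See \cite[5.3.1]{HA} for these facts.

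Let $\Theta^s=\pi_{-s}Z=\THH^s(\Bbbk)$. B\"okstedt's calculation of $\THH_*(\bZ)$ \cite{Bok} and the universal coefficient theorem give
\begin{equation}\label{bok}
\Theta^0=\Bbbk,\qquad\Theta^{2k}\cong\Bbbk/k,\qquad\Theta^{2k-1}=0\qquad(k\geq1),
\end{equation}
and $\THH^*(\Bbbk;M)=M\otimes\Theta^*$ for every torsion free $\Bbbk$-module $M$. The ring $\Theta$ is commutative. We fix a generator $\sigma$ of $\Theta^{qm}\cong\bZ/p^3$ and put $\bar\Theta=\Theta/\Theta^{>qm}$.

\begin{lemma}\label{invariant}
Let $B$ be a ring spectrum that admits a ring map from $H\Bbbk$, and assume that $\pi_*B$ is torsion free and even. Then $\pi_*Z(B)$ has a natural multiplicative filtration with $F^s/F^{s+1}=\pi_*B\otimes\Theta^s$. Up to isomorphism of graded rings under $\bar\Theta$, the quotient
\[
Q(B)=\pi_*Z(B)/F^{qm+1}
\]
depends only on the ring spectrum $B$. If $B$ is an $H\Bbbk$-algebra, then $Q(B)\cong\pi_*B\otimes\bar\Theta$.
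\end{lemma}

\begin{proof}
The Whitehead tower of $B$ gives a multiplicative spectral sequence
\[
\THH^s(\Bbbk;\pi_tB)\Longrightarrow\pi_{t-s}Z(B).
\]
By \eqref{bok} it is concentrated in even degrees, so it collapses and converges. This gives the filtration.

For the second statement we show that the ring map $H\Bbbk\to B$ is unique up to homotopy. We may assume that $B$ is connective. There is only one map to $\tau_{\leq0}B$. For $t>0$, the homotopy classes of lifts along $\tau_{\leq t}B\to\tau_{\leq t-1}B$, if there are any, form a torsor under $\THH^{t+1}(\Bbbk;\pi_tB)=0$. So the spaces of ring maps $H\Bbbk\to\tau_{\leq t}B$ are connected, and the maps between them are surjective on $\pi_1$. Their limit is therefore connected.

If $B$ is an $H\Bbbk$-algebra, then $B\wedge Z\wedge H\Bbbk\to B\wedge H\Bbbk\to B$ gives a ring map $B\wedge Z\to Z(B)$. The resulting map $\pi_*B\otimes\bar\Theta\to Q(B)$ is an isomorphism on filtration quotients.
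\end{proof}

We turn to the construction. Let $A$ be tame, and let $\delta$ be a derivation of $A$ that raises weight by $m$ and is divisible by $p$. Let $x$ be a variable of weight $-m$, and let $A_x$ have $\prod_{j\geq0}A_{e+jm}x^j$ in weight $e$. For composable morphisms $a$ and $b$ of $A$, with $a$ of weight $e$, put
\[
a\star b=\sum_{j\geq0}\frac{e(e+m)\cdots(e+(j-1)m)}{j!}\;a\,\delta^j(b)\,x^j.
\]
This makes sense because $p^j/j!\in\Bbbk$. We extend it linearly to power series in $x$. The formula is that of Coll, Gerstenhaber and Giaquinto \cite{CGG}.

\begin{lemma}
The product $\star$ makes $A_x$ into a graded $\Bbbk[x]$-linear category with $A_x/x=A$.
\end{lemma}

\begin{proof}
The identities of $A$ are units for $\star$. Write $G_e(t)=(1-mt)^{-e/m}$, so that $a\star b=a\,G_e(x\delta)(b)$. Let $a$ and $b$ have weights $e$ and $e'$, and let $s$ and $t$ denote $x\delta$ acting on $b$ and on $c$. Then $a\star(b\star c)$ is given by the operator $G_e(s+t)G_{e'}(t)$. Since $a\,\delta^j(b)$ has weight $e+e'+jm$, the product $(a\star b)\star c$ is given by
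\[
G_e\Big(\frac{s}{1-mt}\Big)G_{e+e'}(t).
\]
Both operators equal $(1-ms-mt)^{-e/m}(1-mt)^{-e'/m}$.
\end{proof}

Next we lift $A_x$ to the sphere. We work in graded spectra. Let $\bS[x]$ be the commutative monoid ring on $x$, which has weight $-m$ and degree zero.

\begin{lemma}\label{lift}
There is a connective graded $\bS[x]$-linear spectral category $\tilde A$ with $\tilde A\wedge H\Bbbk\simeq A_x$.
\end{lemma}

\begin{proof}
Put $R_i=(\tau_{\leq i}\bS)[x]$ and $M_i=\pi_i\bS$. We construct compatible lifts $\tilde A_i$ of $A_x$ over $R_i$ and take their limit. The ring $R_i$ is the pullback of two sections
\[
R_{i-1}\longrightarrow R_{i-1}\oplus\Sigma^{i+1}M_i[x],
\]
one of them trivial. Connective modules, and hence connective algebras, can be glued along this square \cite[16.2.0.2]{SAG}. So $\tilde A_{i-1}$ lifts to $R_i$ if its two base changes are equivalent over $\tilde A_{i-1}$. Both are square-zero extensions of $\tilde A_{i-1}$ by $\Sigma^{i+1}M_i\otimes A_x$, and one is split. By base change to $R_0=\Bbbk[x]$, the obstruction to splitting the other lies in
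\[
\HH^{i+3}_{\Bbbk[x]}(A_x;M_i\otimes A_x).
\]
The group $M_i$ is finite for $i>0$ and zero for $0<i<2p-3$, so we may assume $i+3\geq2p$. The coefficients are the limit of a tower whose layers are copies of $A/p$, shifted in weight. By base change and tameness,
\[
\HH^s_{\Bbbk[x]}(A_x;A/p)\cong\HH^s(A;A/p)=0
\]
in all weights for $s\geq2p$. The Hochschild groups of the tower therefore vanish in degree $s$ and form a surjective system in degree $s-1$. Hence the obstruction group is zero.
\end{proof}

It remains to substitute $\sigma$ for $x$. We use two facts due to Lurie \cite{Rot}, see also \cite[Section 3]{ABM}. Firstly, there is a graded $E_2$-ring $\bS[\beta^{\pm1}]$ with a single sphere in each weight, where $\beta$ has weight $-1$ and degree $q$. Secondly, $\bS[x]$ is obtained from the free graded $E_2$-ring on $x$ by attaching cells of even dimension. So if a graded $E_2$-ring has even homotopy, then each of its classes of degree zero and weight $-m$ is the image of $x$ under an $E_2$-map. Such maps are used in \cite{ABM} to adjoin roots to ring spectra.

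\begin{theorem}\label{construction}
Let $A$ be tame and let $\delta$ be a derivation of weight $m$ that is divisible by $p$. Then $A$ has a realisation $\cB$ with the following property. For each object $I$ the ring spectrum $\cB(I,I)$ admits a map from $H\Bbbk$, and $Q(\cB(I,I))$ is the $\bar\Theta$-algebra $A(I,I)\otimes\bar\Theta$ with product
\begin{equation}\label{star}
a\star b=ab+e\,\sigma\,a\,\delta(b)\qquad(a\in A_e,\ b\in A).
\end{equation}
\end{theorem}

\begin{proof}
The graded $E_2$-ring $Z[\beta^{\pm1}]=Z\wedge\bS[\beta^{\pm1}]$ acts on the graded ring spectrum $K=H\Bbbk\wedge\bS[\beta^{\pm1}]$, and its homotopy is even. Choose an $E_2$-map
\[
\bS[x]\longrightarrow Z[\beta^{\pm1}],\qquad x\longmapsto\sigma\beta^m.
\]
This makes $K$ into an $\bS[x]$-algebra. Put $\cB'=\tilde A\wedge_{\bS[x]}K$ and let $\cB$ be its part of weight zero.

The element $x$ acts as zero on $\pi_*K=\Bbbk[\beta^{\pm1}]$ for degree reasons. So the Postnikov layers of the $\bS[x]$-module $K$ are shifts of $H\Bbbk$, and $\tilde A\wedge_{\bS[x]}H\Bbbk\simeq A_x/x=A$. It follows that the multiplicative map $\pi_0\tilde A\otimes\pi_*K\to\pi_*\cB'$ induces an isomorphism $A[\beta^{\pm1}]\cong\pi_*\cB'$. In weight zero this reads $\pi_{qe}\cB=A_e\beta^e$, so $\cB$ realises $A$.

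Now restrict to the endomorphisms of one object. We have ring maps $H\Bbbk\to K\to\cB'$. The composite
\[
\tilde A\wedge Z[\beta^{\pm1}]\wedge H\Bbbk\longrightarrow\tilde A\wedge K\longrightarrow\cB'
\]
corresponds to a map of graded ring spectra $\tilde A\wedge Z[\beta^{\pm1}]\to Z(\cB')$. Its two restrictions to $\bS[x]$ agree, as both correspond to the $\bS[x]$-linear extension of $H\Bbbk\to\cB'$. On homotopy groups we obtain maps from $A_x$ and $\Theta[\beta^{\pm1}]$ to $\pi_*Z(\cB')$ that have commuting images and identify $x$ with $\sigma\beta^m$.

Multiplying elements of weight $e$ by $\beta^e$ gives a ring map
\[
A_x\otimes_{\Bbbk[x]}\bar\Theta\longrightarrow Q(\cB),
\]
where $x$ acts on $\bar\Theta$ as $\sigma$. Since $\sigma^2=0$ in $\bar\Theta$, the source is $A\otimes\bar\Theta$ with the product \eqref{star}. By Lemma~\ref{invariant} the map is an isomorphism on filtration quotients, and hence an isomorphism.
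\end{proof}

When $A$ is commutative, the effect of the construction is easy to see.

\begin{ex}
Let $2\leq r\leq2p-5$ and $A=BP\langle r\rangle_*$, which is tame. Take $\delta=p\,v_1^{m+1}\partial/\partial v_1$. For the resulting ring spectrum $B$ we have
\[
v_2\star v_1-v_1\star v_2=(p+1)p\,\sigma\,v_1^{m+1}v_2\neq0
\]
in $Q(B)$, so $B$ is not an $H\Bbbk$-algebra. By \cite[Example 1.2]{PP} and Lemma~\ref{heller}, $B$-modules form a non-algebraic model for the homotopy category of $BP\langle r\rangle$-modules. This model is exotic, since the mapping spectra between compact $B$-modules are $K(1)$-acyclic and $BP\langle r\rangle$ is not.
\end{ex}

\section{Non-algebraic models}\label{sec:count}

We are going to apply Theorem~\ref{construction} to $\cI$ and to distinguish the resulting models by the endomorphisms of a single object, namely
\[
W=E(1)/p^\infty.
\]

We recall some facts about height one from \cite{Bou85}. Let $\psi$ be the Adams operation $\psi^{1+p}$ and let $\Lambda=\bZ_p[[1+p\bZ_p]]=\bZ_p[[\psi-1]]$. A $p$-power torsion $E(1)_*E(1)$-comodule amounts to $q$ discrete $\Lambda$-modules, its parts in degrees $0,\dots,q-1$. The comodule $E(1)_*W$ corresponds to the injective hull of $\bF_p$ in degree zero. If $w$ denotes the self-map $v_1$ of $W$, then
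\[
[W,W]_*=\bigoplus_{e\in\bZ}\Lambda w^e,\qquad w\psi w^{-1}=\rho\psi,\qquad\rho=(1+p)^{1-p}.
\]

The category of $E(1)_*E(1)$-comodules is an exact localisation of $\cA$, under which $E_*X$ goes to $E(1)_*X$ \cite{HS05}. The right adjoint is fully faithful and preserves injectives. So $W=X_I$ for an object $I$ of $\cI$, which we also denote by $W$.

\begin{lemma}\label{intrinsic}
Every triangulated self-equivalence $\Phi$ of $\Ho(L_n\Sp)$ takes $W$ to a suspension of $W$.
\end{lemma}

\begin{proof}
The thick subcategories of compact objects form a finite chain, and $\Ho(L_1\Sp)$ is the right orthogonal of one of them \cite[Section 6]{HS99}. So $\Phi$ restricts to a self-equivalence of $\Ho(L_1\Sp)$. It preserves rational spectra, and hence also their left orthogonal, the rationally trivial spectra. For rationally trivial $X$ and $Y$ the Adams spectral sequence takes the form
\[
E_2^{s,t}=\bigoplus_{i=0}^{q-1}\Ext^s_\Lambda(E(1)_iX,E(1)_{i+t}Y)\Longrightarrow[X,Y]_{t-s}.
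\]
The only possible differential is $E_2^{0,t}\to E_2^{2,t+1}$, so the line $s=1$ survives.

Let $V=L_1\bS/p$. The spectral sequence shows that $[V,V]_{-1}$ has length two. As $\Phi V$ is compact in $\Ho(L_1\Sp)$, the modules $M_i=E(1)_i\Phi V$ are finite. Consider a finite $\Lambda$-module $M\neq0$. The lengths of the groups $\Ext^s_\Lambda(M,M)$ have alternating sum zero, by reduction to $\bF_p$ in each variable. Moreover $\Ext^2_\Lambda(M,M)$ surjects onto $\Ext^2_\Lambda(\bF_p,\bF_p)\neq0$. So $\Ext^1_\Lambda(M,M)$ has length at least two. Equality forces $\Hom_\Lambda(M,M)=\bF_p$ and hence $M=\bF_p$. Thus exactly one of $M_0,\dots,M_{q-1}$ is non-zero, and it is $\bF_p$. After suspending $\Phi$ we may assume that it is $M_0$.

Put $N_t=E(1)_t\Phi W$. We now have a spectral sequence
\[
\Ext^s_\Lambda(\bF_p,N_t)\Longrightarrow[V,W]_{t-s},
\]
whose target is $\bF_p$ in degrees divisible by $q$ and zero otherwise. For $t\not\equiv1$ modulo $q$ it follows that $\Ext^1_\Lambda(\bF_p,N_t)=0$, so $N_t$ is injective. In particular $N_2$ is injective, so $\Hom_\Lambda(\bF_p,N_1)$ survives and $N_1=0$. The spectral sequence is therefore concentrated on the line $s=0$. So $N_0$ is the injective hull of $\bF_p$ and $N_1,\dots,N_{q-1}$ vanish. Hence $\Phi W\simeq W$.
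\end{proof}

We next define derivations of $\cI$. Let $U=1+p^3\bZ_p$ and
\[
\Lambda'=\bZ_p[[U]]=\bZ_p[[\psi^{p^2}-1]]\subset\Lambda.
\]
For a formal group law over a $\bZ/p^3$-algebra and $u\in U$, the series $[u]$ is a strict automorphism. It commutes with all isomorphisms, and its coefficients are locally constant in $u$. Consequently $\Lambda'$ acts naturally on all comodules that are killed by $p^3$. At height one this is the action by Adams operations. We normalise it, inverting $u$ if necessary, so that on the $p^3$-torsion of $W$ it is given by $\Lambda'\subset[W,W]_0$. Multiplication by $v_1^m$ is a natural map of such comodules as well, because $\eta_R(v_1)\equiv v_1$ modulo $p$.

Fix $f\in\Lambda'$. For each $I\in\cI$, use injectivity to extend the endomorphism $fv_1^m$ of the $p^3$-torsion $I[p^3]$ to a morphism $z_I\in\cI_m(I,I)$. We choose $z_W=fw^m$. For a morphism $a:I\to J$ of $\cI$, the map $z_Ja-az_I$ vanishes on $I[p^3]$. As $I$ is $p$-divisible, this map is uniquely divisible by $p^3$. Hence
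\[
\delta_f(a)=\frac{z_Ja-az_I}{p^2}
\]
is a derivation of weight $m$ that is divisible by $p$.

Let $\cB_f$ be the realisation given by Theorem~\ref{construction}. Then $\cC_f=\Perf(\cB_f)$ is a model by Theorem~\ref{morita}. We put $Q_f=Q(\cB_f(W,W))$, and we now describe this ring.

Write $\nu$ for the $p$-adic valuation, so that $\nu(\rho^i-1)=1+\nu(i)$. Let $\gamma$ be the automorphism of $\Lambda$ with $\gamma(\psi)=\rho\psi$. Then $\gamma^i$ is the identity modulo $p^{1+\nu(i)}$, and $\gamma$ is the identity on $\Lambda'/p^3$. We have
\[
\delta_f(\psi)=c\,p^2f\psi w^m,\qquad\text{where }c=(\rho^m-1)/p^4\in\Bbbk^\times.
\]
The part of $Q_f$ in degree zero is
\[
P=\bigoplus_{k=0}^m\Lambda w^k\otimes\Theta^{qk}.
\]
On $P$ the second term of \eqref{star} vanishes, since $e=0$ for $k=0$ and $\sigma\Theta^{qk}=0$ in $\bar\Theta$ for $k>0$. So the ring $P$ does not depend on $f$. It is commutative, because $\Theta^{qk}$ is killed by $p^{\nu(k)}$ for $k>0$. Let $P_+$ be the nilpotent ideal formed by the summands with $k>0$, and let $\gamma$ act on $P$ through $\Lambda$. Put
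\[
\tau=c\,p^2\sigma w^m\in P_+.
\]
The annihilator of $\tau$ in $\Lambda$ is $p\Lambda$. By \eqref{star}, conjugation by the unit $w$ of $Q_f$ is an automorphism $\gamma_f$ of $P$ with
\begin{equation}\label{conj}
\gamma_f(\psi)=\rho\psi(1+\tau f),\qquad\gamma_f=\gamma\ \text{ on }\ \bZ_p+P_+.
\end{equation}
The next lemma says that the factor $1+\tau f$ cannot be removed by choosing another lift of $\psi$.

\begin{lemma}\label{coboundary}
If $h\in1+P_+$ and $\lambda\in\Lambda'$ satisfy $\gamma(h)/h=1+\tau\lambda$, then $p$ divides $\lambda$.
\end{lemma}

\begin{proof}
Since $p^j/j\in p\Bbbk$, the series $\log(1+pa)=\sum_{j\geq1}(-1)^{j-1}(p^j/j)a^j$ is a well defined homomorphism from $1+pP_+$ to $P_+$. We have
\[
P_+=\bigoplus_{k=1}^m\ \bigoplus_{i=0}^{p^2-1}\psi^i\Lambda'w^k\otimes\Theta^{qk}.
\]
Let $\pi$ be the projection onto the summand with $k=m$ and $i=0$. As $\gamma$ is the identity modulo $p$, we get a homomorphism $h\mapsto\pi\log(\gamma(h)/h)$ on $1+P_+$. Its value on the given $h$ is $\tau\lambda$, so it suffices to show that it vanishes.

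The group $1+P_+$ is generated by the elements $h=1+\epsilon\psi^i$ with $\epsilon\in\Lambda'w^k\otimes\Theta^{qk}$ and $1\leq k\leq m$. Such an $\epsilon$ is killed by $p^{\nu(k)}$, hence by $p^3$, and so is fixed by $\gamma$. Therefore
\[
\log(\gamma(h)/h)=\sum_{j\geq1}(-1)^{j-1}\,\frac{\rho^{ij}-1}{j}\,\epsilon^j\psi^{ij},
\]
as this is an identity of power series over $\Bbbk$ in the variable $\epsilon\psi^i$. The $j$th term contributes to $\pi$ only if $kj=p^3$ and $p^2$ divides $ij$. In that case its coefficient has valuation
\[
1+\nu(i)\geq3-\nu(j)=\nu(k),
\]
so the term is zero.
\end{proof}

\begin{proposition}\label{distinct}
If $Q_f$ and $Q_{f'}$ are isomorphic as graded $\bar\Theta$-algebras, then $f'\equiv fg^{p^3}$ modulo $p$ for some unit $g$ of $\Lambda$.
\end{proposition}

\begin{proof}
Let $\phi:Q_f\to Q_{f'}$ be an isomorphism. Modulo $\Theta^{>0}$ it induces an automorphism $\bar\phi$ of $[W,W]_*$, with $\bar\phi(w)=gw$ for a unit $g$ of $\Lambda$. The relation $w\psi=\rho\psi w$ shows that $\kappa=\bar\phi(\psi)/\psi$ is fixed by $\gamma$. So the power series $\kappa$ takes the same value at all the points $\psi=\rho^i$, and is therefore a constant in $\bZ_p$. Since $\bar\phi$ preserves the maximal ideal of $\Lambda$, it is continuous and $\kappa\equiv1$ modulo $p$. Thus $\bar\phi$ is the identity on $\Lambda/p$. As $[W,W]_*/p$ is commutative, we obtain
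\[
\phi(\tau f)=\tau fg^m.
\]

Write $\phi(\psi)=\kappa\psi h$ with $h\in1+P_+$. The units $\phi(w)$ and $w$ differ by a unit of the commutative ring $P$, so $\gamma_{f'}\phi=\phi\gamma_f$ on $P$. Evaluating at $\psi$ and using \eqref{conj} gives
\[
\kappa\rho\psi(1+\tau f')\gamma(h)=\kappa\rho\psi h(1+\tau fg^m).
\]
Hence $\gamma(h)/h=1+\tau(fg^m-f')$. Modulo $p$ the element $g^m$ lies in $\Lambda'$, so Lemma~\ref{coboundary} applies and gives the result.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{main}]
The first part is Corollary~\ref{unique}, and the upper bound in the second part is Lemma~\ref{upper}.

Suppose that $\cC_f\simeq\cC_{f'}$. By Theorem~\ref{morita} and Lemma~\ref{intrinsic}, the equivalence takes $y(W)$ to a suspension of $y(W)$. So the ring spectra $\cB_f(W,W)$ and $\cB_{f'}(W,W)$ are equivalent, and $Q_f\cong Q_{f'}$ by Lemma~\ref{invariant}. Write $\Lambda'/p=\bF_p[[s]]$ with $s=\psi^{p^2}-1$. By Proposition~\ref{distinct}, the reductions of $f$ and $f'$ differ by a unit of $\bF_p[[s^p]]$.

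Now let $f$ run through lifts of the $2^{\aleph_0}$ series
\[
1+s\,h,\qquad h\in\bF_p[[s^p]].
\]
No two of these series differ by a unit of $\bF_p[[s^p]]$, because $1$ and $s$ are linearly independent over that ring. The corresponding models $\cC_f$ are therefore pairwise inequivalent.

If one of them were algebraic, then $\cB_f(W,W)$ would be an $H\Bbbk$-algebra. Lemma~\ref{invariant} would give $Q_f\cong Q_0$, contradicting Proposition~\ref{distinct}.

Finally, if one of them were equivalent to $L_n\Sp$, then by Lemma~\ref{intrinsic} the function spectrum $F(W,W)$ would be an $H\Bbbk$-module. Its reduction modulo $p$ would then be a non-zero $E(1)$-local $H\bF_p$-module. This is impossible, as $H\bF_p$ is $E(1)$-acyclic. So all of these models are exotic.
\end{proof}

\end{document}
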